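# The Borsuk number is exponential in the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $\varepsilon>0$ such that, for every large $d$, some subset of $\{0,1\}^d$ cannot be partitioned into fewer than $e^{\varepsilon d}$ parts of smaller diameter. Earlier lower bounds had the form $c^{\sqrt d}$. Together with Schramm's upper bound, this shows that the Borsuk number of $\mathbb R^d$ is $e^{\Theta(d)}$. We also prove an exponential lower bound for sets of diameter one on a sphere of any fixed radius $r>1/2$. These results answer two questions of Kalai.

## 1. Introduction

Let $b(d)$ be the least integer such that every set of diameter one in $\mathbb R^d$ can be partitioned into $b(d)$ parts of smaller diameter. Define $b_r(d)$ in the same way for sets of diameter one lying on a sphere of radius $r$ in $\mathbb R^d$.

### Previous results

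Kahn and Kalai [13] disproved Borsuk's conjecture $b(d)=d+1$ using the Frankl–Wilson theorem [7]. The asymptotic lower bounds known to us are as follows.

| Lower bound for $b(d)$ | Source |
|---|---|
| $1.2^{\sqrt d}$ | Kahn and Kalai [13] |
| $(1.2255\ldots+o(1))^{\sqrt d}$ | Raigorodskii [19] |
| $(1.37+o(1))^{\sqrt d}$, with base $1.3839$ along a subsequence | Akhiiarov, Koshelev, Kupavskii and Raigorodskii [1] |
| $(2^{1/\sqrt2}+o(1))^{\sqrt d}=(1.632\ldots+o(1))^{\sqrt d}$, for an infinite set | follows from the double-cap theorem of Ibiapina, Gomes, Pio, Belo and Ferreira [10] via $x\mapsto x\otimes x$ |

Schramm [21], and also Bourgain and Lindenstrauss [3], proved that $b(d)\le(\sqrt{3/2}+o(1))^d$.

For spheres, Kupavskii and Raigorodskii [16] proved that $b_r(d)\ge(c+o(1))^{d^{1/(2k)}}$ for some $c>1$ when $r>\frac12\sqrt{(2k+1)/(2k)}$. See also [1].

Kalai [14, §2.1] asked whether $b(d)$ is exponential in $d$. He asked the same question for $b_r(d)$ at each fixed radius [14, §2.5]. We answer both questions affirmatively.

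### New results

**Theorem 1.** There is $\varepsilon>0$ such that, for every sufficiently large $d$, there is a constant-weight set $X\subset\{0,1\}^d$ of positive diameter in which every subset of smaller diameter has at most $e^{-\varepsilon d}|X|$ points. Consequently
$$b(d)=e^{\Theta(d)}.$$

The same sets work in every $\ell_p^d$ with $1\le p<\infty$. In the language of Larman's problem, they are uniform $s$-intersecting families on $d$ points that cannot be covered by fewer than $e^{\varepsilon d}$ families that are $(s+1)$-intersecting.

**Theorem 2.** For every $r>1/2$ there is $\varepsilon_r>0$ such that $b_r(d)\ge e^{\varepsilon_r d}$ for all sufficiently large $d$. Finite sets witness this bound.

The range of $r$ is best possible, since $b_{1/2}(d)=d+1$. Our constants are extremely small, and we do not try to optimize them.

### Method and credits

The starting point is Raigorodskii's work on chromatic numbers of spheres [20]. By tuning the modulus in the Frankl–Wilson method, he moves the forbidden distance arbitrarily close to the largest possible distance while keeping an exponential bound.

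We use this freedom to make the forbidden distance *equal* to the diameter. We forbid two codewords of length $N$ to agree in exactly $\delta N$ positions, where $\delta>0$ is as small as we like. Over an alphabet of size $\Lambda$, the Hamming distance remains a squared Euclidean distance after a coordinatewise perturbation of size $1/\Lambda$. When $\delta\ll1/\Lambda$, such a perturbation can change which pairs are farthest apart, and it multiplies the dimension by only a constant.

To choose the perturbation, we build a linear code with a test at each position. Outside a small subspace, every codeword either has exactly $\delta N$ zero symbols or fails most tests. The perturbation shortens differences that fail tests. A random choice of points avoids differences in the exceptional subspace.

Kalai [14] suggested combining algebraic-geometry codes with Frankl–Wilson methods. Checking computations by multiplying such codewords and applying automorphisms is familiar from probabilistically checkable proofs [2]. We also use the following ideas, and prove the versions we need:

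- the Croot–Lev–Pach rank argument [5, 6], and Green's application of it to polynomial images [8];
- a polynomial lemma on slices of the kind proved by Hegedűs [9];
- quaternion norm equations to express local conditions, as in Poonen [18];
- Cassels' argument for small zeros of quadratic forms [4];
- the Kleitman–Winston container algorithm [15].

## 2. Curves and parameters

Besides the Riemann–Roch and Hasse–Minkowski theorems, we use two published results. For a prime $\ell\ge7$, put
$$\Gamma=\mathrm{PSL}_2(\mathbb F_\ell),\qquad n=|\Gamma|=\frac{\ell(\ell^2-1)}2,\qquad
\sigma_1=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad \sigma_2=\begin{pmatrix}1&0\\1&1\end{pmatrix}.$$

**Fact A** (a consequence of Selberg's theorem; see [17, §4.4]). There is an absolute integer $B\ge1$ with the following property. In the graph on $\Gamma$ with edges $\{\gamma,\sigma_i\gamma\}$, $i=1,2$, every set $Y$ with $|Y|\le n/2$ has at least $|Y|/B$ boundary edges.

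**Fact B** (Igusa [11], Ihara [12]). Let $p\ge5$ be a prime different from $\ell$, and let $q=p^2$. The modular curve of full level $\ell$ has a smooth, projective, geometrically connected model $\mathcal C$ over $\mathbb F_q$ that is Galois over the $j$-line with group $\Gamma$. Its genus satisfies
$$2g-2=n\left(\tfrac16-\tfrac1\ell\right).$$
Each of the $\lfloor p/12\rfloor$ supersingular $j$-invariants other than $0$ and $1728$ lies in $\mathbb F_q$ and splits completely in $\mathcal C$.

(This is the cover defined by the projective Galois representation on $\ell$-torsion. The splitting occurs because the $p^2$-Frobenius at these supersingular points is the scalar $\pm p$.)

### Parameters

Define the absolute constants
$$M=4B+2,\qquad C=10M+24,\qquad m=2C+4,\qquad m_*=(2B+2)m,$$
$$J=4m_*,\qquad L=72J^2,\qquad R_0=90JL,\qquad R=(J+1)(J+R_0).$$
Fix any prime $p\ge12(J+1)$, and put $q=p^2$ and $\Lambda=q^R$. These quantities stay fixed while $\ell\to\infty$. Throughout, $\ell$ is sufficiently large in terms of $p$.

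Let $Q$ be the largest power of $p$ not exceeding $n/(12pJ\Lambda)$. Define $t$ by
$$Q\le t<2Q,\qquad t\equiv n\pmod Q,$$
and put $N=Jn$. Then
$$Q\ge\frac{n}{12p^2J\Lambda},\qquad Jt\le\frac n{12},\qquad 3p\Lambda Jt\le\frac N2.\tag{1}$$

### Function spaces

Let $K=\mathbb F_q(\mathcal C)$. Choose $J+1$ of the split fibres and call them $S_1,\dots,S_J,S_\infty$. Each consists of $n$ rational points, on which $\Gamma$ acts simply transitively. Put
$$\mathcal P=S_1\cup\dots\cup S_J,\qquad H=\sum_{P\in S_\infty}P,\qquad V_a=\mathcal L(aH),$$
where $\mathcal L(D)=\{f:\operatorname{div}f+D\ge0\}\cup\{0\}$. Thus $|\mathcal P|=N$.

Write $f^\sigma=f\circ\sigma$. Each $V_a$ is $\Gamma$-invariant, and $V_aV_b\subset V_{a+b}$. A nonzero element of $V_a$ is regular on $\mathcal P$ and has at most $an$ zeros.

Since $0\le g-1\le n/12$, Riemann–Roch gives the following.

- **(R1)** $\dim\mathcal L(D)\ge\deg D-n/12$, and $\dim V_a\le an$ for $a\ge1$.
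- **(R2)** Let $D=\sum D_PP$, and let $Z$ be a set of rational points with $\deg D-|Z|\ge n$. For a function in $\mathcal L(D)$, the coefficients of order $-D_P$ in its local expansions at the points $P\in Z$ can be prescribed arbitrarily.

In particular, functions in $V_2$ take arbitrary prescribed values on any set of at most $n$ points of $\mathcal P$.

For each $j\in\{1,\dots,J\}$, fix a set $T_j^0\subset S_j$ of size $t$.

## 3. A forbidden number of agreements

Let $G_1$ be the $\mathbb F_q$-vector space of tuples
$$\big((c_j)_{j\le J},(c_{jk})_{j,k\le J}\big)\in V_4^J\times V_8^{J^2}$$
satisfying the linear conditions
$$c_{jk}=c_k\ \text{ on }S_j\qquad\text{for all }j,k.\tag{2}$$
By (R1), $\dim G_1\le12J^2n$.

Let $\mathcal S\subset G_1$ consist of the tuples for which $c_{jk}=c_jc_k$ for all $j,k$, and each $c_j$ has exactly $t$ zeros in $S_j$. Zeros in $S_j$ are always counted without multiplicity. For such a tuple, (2) with $k=j$ shows that $c_j$ is $\{0,1\}$-valued on $S_j$.

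Let $\alpha$ be the largest density $|A|/|G_1|$ of a set $A\subset G_1$ with $(A-A)\cap\mathcal S=\varnothing$. Since $0\notin\mathcal S$, we have $\alpha\ge1/|G_1|$.

**Proposition 3.** There is $\varepsilon_0=\varepsilon_0(p)>0$ such that $\alpha\le2e^{-\varepsilon_0n}$.

We use the following identity for integers $a\ge0$:
$$\binom{a-1}{Q-1}=\sum_{i=0}^{Q-1}(-1)^i\binom ai\equiv
\begin{cases}1,&Q\mid a,\\0,&Q\nmid a\end{cases}\pmod p.\tag{3}$$
Since $Q$ is odd, both expressions are the coefficient of $X^{Q-1}$ in $(1-X)^{a-1}$. Modulo $p$, this coefficient depends only on $a\bmod Q$, because $(1-X)^Q\equiv1-X^Q$. The cases $0\le a<Q$ are immediate.

Let $W\subset V_1$ be the space of functions vanishing on every $T_j^0$. By (R1) and (1), $\dim W\ge n/2$. Let $\mathcal W\subset W\times V_2$ consist of the pairs having exactly $t$ common zeros in each $S_j$.

**Lemma 4.** If a polynomial $h$ on $W\times V_2$ has degree less than $Q$ and vanishes on $\mathcal W$, then $h(0,0)=0$.

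*Proof.* For $w\in W$, let $\operatorname{wt}_j(w)$ be the number of points of $S_j$ at which $w$ is nonzero.

*Step 1. If $w\ne0$ and $Q\mid\operatorname{wt}_j(w)$ for all $j$, then $h(w,0)=0$.*

Let $Z_j$ be the zero set of $w$ in $S_j$, and let $Z=\bigcup_jZ_j$. Since $|Z|\le n$, evaluation on $Z$ has a linear right inverse $\iota:\mathbb F_q^Z\to V_2$.

The number $r_j=|Z_j|-t$ is a nonnegative multiple of $Q$. As $t\ge Q$, we can choose $Y_j\subset Z_j$ of size $r_j+Q-1$. Whenever $A=\bigcup_jA_j$ with $A_j\subset Y_j$ and $|A_j|=r_j$, the pair $(w,\iota(\mathbf 1_A))$ lies in $\mathcal W$.

Sum the polynomial $u\mapsto h(w,\iota(u))$ over all these vectors $\mathbf 1_A$. The sum is zero. Monomials involving a variable outside $\bigcup_jY_j$ contribute nothing. Any other monomial involves $i_j<Q$ distinct variables from each $Y_j$, and its sum is
$$\prod_j\binom{r_j+Q-1-i_j}{Q-1}.$$
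By (3), this is $1$ in $\mathbb F_q$ for the constant monomial and $0$ for every other monomial. Hence $h(w,0)=0$.

*Step 2.* Define $F:W\to\mathbb F_q$ by
$$F(w)=\prod_{j=1}^J\binom{\operatorname{wt}_j(w)-1}{Q-1}.$$
Modulo $p$, the number $\binom{\operatorname{wt}_j(w)}i$ is the $i$th elementary symmetric polynomial in the values $w(P)^{q-1}$, $P\in S_j$. By (3) and (1), the function $F(w)h(w,0)$ is therefore a polynomial of degree at most
$$J(Q-1)(q-1)+Q-1<(q-1)\dim W.$$
As in the Chevalley–Warning theorem, its sum over $W$ is zero. By (3) and Step 1, every term with $w\ne0$ vanishes. Since $F(0)=1$, we get $h(0,0)=0$. ∎

*Proof of Proposition 3.* Let $\iota_j:\mathbb F_q^{S_j}\to V_2$ be a linear right inverse to evaluation on $S_j$. For $(w,w')\in W\times V_2$, define
$$c_j=w\,\iota_j\big(w^{q-2}|_{S_j}\big)+w'\,\iota_j\big((w')^{q-2}(1-w^{q-1})|_{S_j}\big)\in V_4,
\qquad c_{jk}=c_jc_k.$$
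Every $c_k$ vanishes at all common zeros of $w,w'$ in $\mathcal P$. At every other point of $S_j$ we have $c_j=1$. Thus (2) holds.

We have defined a polynomial map $\Phi:W\times V_2\to G_1$ of degree at most $4(q-1)$, with $\Phi(0)=0$ and $\Phi(\mathcal W)\subset\mathcal S$. Put
$$k=\left\lfloor\frac{Q-1}{4(q-1)}\right\rfloor.$$
By Lemma 4, every polynomial of degree at most $k$ that vanishes on $\mathcal S$ also vanishes at $0$.

On such polynomials, evaluation at $0$ is therefore a linear combination of evaluations on $\mathcal S$. So there is a function $\mu:G_1\to\mathbb F_q$, supported on $\mathcal S\cup\{0\}$, with
$$\mu(0)=1,\qquad \sum_z\mu(z)h(z)=0\quad\text{for every polynomial }h\text{ of degree at most }k.$$

Identify $G_1$ with $\mathbb F_q^D$ and write
$$\mu(x)=\sum_z\mu(z)\prod_{i=1}^D\big(1-(x_i-z_i)^{q-1}\big).$$
All terms of degree at most $k$ in $z$ cancel. Hence $\mu$ has total degree at most $(q-1)D-k$, and degree at most $q-1$ in each variable.

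If $(A-A)\cap\mathcal S=\varnothing$, the matrix $(\mu(x-y))_{x,y\in A}$ is the identity. Each monomial of $\mu(x-y)$ has degree at most $((q-1)D-k)/2$ in $x$ or in $y$. The rank is thus at most twice the number of vectors in $\{0,\dots,q-1\}^D$ with coordinate sum at most this value. Hoeffding's inequality gives
$$|A|\le2q^D\exp\left(-\frac{k^2}{2(q-1)^2D}\right).$$
Finally, $D\le12J^2n$, and by (1) the ratio $k/n$ is bounded below by a positive constant depending only on $p$. ∎

## 4. Equations that count zeros

We now express the condition "$c$ has exactly $t$ zeros in $S_j$" by a bounded number of equations of bounded degree over $K$. Fix $j$ throughout this section.

Choose the following data:

- a nonsquare $\eta\in\mathbb F_q$;
- a function $\pi\in V_1$ with divisor $\sum_{P\in S_j}P-H$, pulled back from the base line of the cover;
- a function $\theta\in V_2$ equal to $0$ on $T_j^0$ and to $1$ on $S_j\setminus T_j^0$.

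Put $\varpi=\pi(1+\pi)^{2M}\in V_{2M+1}$. It has order $1$ at each point of $S_j$ and order $-(2M+1)$ at each point of $S_\infty$. Define
$$\operatorname{Nm}(f,x,y,z)=f^2-\eta x^2-\pi(y^2-\eta z^2).$$
For $P\in S_j$, the element $\eta$ is a nonsquare in the residue field, and $\operatorname{ord}_P\pi=1$. Hence
$$\operatorname{ord}_P\operatorname{Nm}(f,x,y,z)=\min\{2\operatorname{ord}_Pf,\ 2\operatorname{ord}_Px,\ 1+2\operatorname{ord}_Py,\ 1+2\operatorname{ord}_Pz\}.\tag{4}$$
In particular, $\operatorname{Nm}$ is anisotropic over $K$.

For $c\in V_4$, let $\mathcal E_j(c)$ be the following system in the fifteen unknowns
$$a=\big(\lambda,s_1,s_2,(f_i,x_i,y_i,z_i)_{i=0,1,2}\big)\in K^{15}:$$

$$\operatorname{Nm}(f_i,x_i,y_i,z_i)=-\varpi\lambda^2\qquad(i=0,1,2),\tag{E1}$$

$$\lambda^{2B}f_i=\prod_{b=-B}^B(s_i-b\lambda)\qquad(i=1,2),\tag{E2}$$

$$\lambda^{\sigma_1}\lambda^{\sigma_2}\big(f_0-(c-\theta)\lambda+s_1+s_2\big)
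=\lambda\big(\lambda^{\sigma_2}s_1^{\sigma_1}+\lambda^{\sigma_1}s_2^{\sigma_2}\big).\tag{E3}$$

If $a$ is a solution, so is $\nu a$ for every $\nu\in K$. When $\lambda=1$, equation (E3) reads
$$f_0=c-\theta-\sum_{i=1}^2\big(s_i-s_i^{\sigma_i}\big).\tag{5}$$

**Lemma 5.** Let $c\in V_4$ be $\{0,1\}$-valued on $S_j$. If $\mathcal E_j(c)$ has a nonzero solution, then $c$ has exactly $t$ zeros in $S_j$.

*Proof.* If $\lambda=0$, then (E1) and anisotropy give $f_i=x_i=y_i=z_i=0$, and (E2) gives $s_1=s_2=0$. So $\lambda\ne0$, and we may scale to $\lambda=1$.

By (E1) and (4), each $f_i$ is regular and zero at every $P\in S_j$. By (E2), each $s_i$ is then regular at $P$, and $s_i(P)$ is the residue of an integer $\phi_i(P)\in[-B,B]$. Now (5) gives
$$c(P)-\theta(P)=\sum_{i=1}^2\big(\phi_i(P)-\phi_i(\sigma_iP)\big)\qquad(P\in S_j)\tag{6}$$
modulo $p$. Regard $c(P)$ and $\theta(P)$ as integers in $\{0,1\}$. The two sides differ by at most $4B+1<p$, so (6) holds over $\mathbb Z$.

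Summing over the $\Gamma$-invariant set $S_j$ gives $\sum_Pc(P)=\sum_P\theta(P)=n-t$. ∎

For the converse we need solutions with few poles. The *common pole divisor* of a tuple of functions is the least effective divisor $E$ such that all of them lie in $\mathcal L(E)$.

**Lemma 6.** If $f\in V_M$ vanishes on $S_j$, then $\operatorname{Nm}(f,x,y,z)=-\varpi$ has a solution $(x,y,z)\in K^3$ whose common pole divisor has degree at most $(3M+8)n$.

*Proof.* Put $h=f^2+\varpi$ and consider the quadratic form
$$\Psi(X)=\eta X_1^2+\pi(X_2^2-\eta X_3^2)-hX_4^2.$$
Its coefficients lie in $\mathcal L(D)$, where $D=(2M+1)H$.

At a place outside $S_j\cup S_\infty$, the first three coefficients are units, so $\Psi$ is isotropic over the completion. At $P\in S_j\cup S_\infty$, both $h$ and $\pi$ have odd order. Then $h/\pi$ has even order, so it is a norm from the unramified extension $K_P(\sqrt\eta)$, and again $\Psi$ is isotropic. By Hasse–Minkowski, $\Psi$ is isotropic over $K$. By (4), every nontrivial zero has $X_4\ne0$.

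The *height* of a nonzero vector $v\in K^4$ is
$$-\sum_P\deg P\cdot\min_i\operatorname{ord}_Pv_i.$$
It equals minus the degree of the line subbundle of $\mathcal O_{\mathcal C}^4$ spanned by $v$. Choose a nontrivial zero of least height $\kappa$, and let $\mathcal A$ be its line subbundle.

The bundle $\mathcal O^4/\mathcal A$ has rank $3$ and degree $\kappa$. Take a line bundle $\mathcal N$ of degree $\lfloor\kappa/3\rfloor-g$. By Riemann–Roch,
$$\chi\big((\mathcal O^4/\mathcal A)\otimes\mathcal N^{-1}\big)=\kappa-3\deg\mathcal N+3(1-g)>0.$$
So there is a nonzero morphism $\mathcal N\to\mathcal O^4/\mathcal A$.

Let $v$ be a local section of $\mathcal A$. Let $w$ be a local lift to $\mathcal O^4$ of the image of a section of $\mathcal N$. Writing $\Psi(\cdot,\cdot)$ for the symmetric bilinear form with $\Psi(w,w)=\Psi(w)$, set
$$v'=\Psi(w)v-2\Psi(v,w)w.$$
Direct substitution shows that $\Psi(v')=0$, and that $v'$ does not change when a section of $\mathcal A$ is added to $w$. The formula is linear in $v$ and quadratic in $w$, so it defines a morphism
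$$\mathcal A\otimes\mathcal N^{\otimes2}\longrightarrow\mathcal O(D)^4.$$

This morphism is nonzero. Otherwise $v$ and $w$ would span a totally isotropic plane over $K$, which would meet the hyperplane $X_4=0$ nontrivially.

We therefore obtain a nontrivial zero of height at most $\kappa-2\deg\mathcal N+\deg D$. Minimality gives $2\deg\mathcal N\le\deg D$, and hence
$$\kappa\le\tfrac32(2M+1)n+3g+2\le(3M+8)n.$$
Scale the minimal zero to $(x,y,z,1)$. Its height is the degree of the common pole divisor of $x,y,z$. ∎

**Lemma 7.** Let $c\in V_4$ be $\{0,1\}$-valued on $S_j$, with exactly $t$ zeros there. Then $\mathcal E_j(c)$ has solutions $a',a''\in V_{m-2}^{15}$ such that $(a'(P),a''(P))\ne0$ for every $P\in\mathcal P$.

*Proof.* On $S_j$, regard $c-\theta$ as an integer function with values in $\{-1,0,1\}$. Its total sum is zero. Its sum over any $Y\subset S_j$ therefore has absolute value at most $\min(|Y|,n-|Y|)$. By Fact A, this is at most $B$ times the number of boundary edges of $Y$.

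The integral max-flow min-cut theorem now gives functions $\phi_1,\phi_2:S_j\to\mathbb Z\cap[-B,B]$ satisfying (6). Here $\phi_i(P)$ is the signed flow from $P$ to $\sigma_i^{-1}P$.

Choose $s_i\in V_2$ equal to $\phi_i$ modulo $p$ on $S_j$. Set $\lambda=1$, and define $f_1,f_2$ by (E2) and $f_0$ by (5). These three functions lie in $V_M$ and vanish on $S_j$. Three applications of Lemma 6 complete them to a solution $a$, whose common pole divisor $E$ satisfies
$$\deg E\le Mn+3(3M+8)n=Cn.$$

By (R1), choose a nonzero $\nu'\in\mathcal L((C+1)H-E)$ and put $a'=\nu'a$. Let $Z$ be the zero set of $\nu'$ in $\mathcal P$. Then $|Z|\le(C+1)n$, and the first coordinate of $a'$ is nonzero on $\mathcal P\setminus Z$.

By (R2), choose $\nu''\in\mathcal L((2C+2)H-E)$ with order exactly $E_P$ at every $P\in Z$. Put $a''=\nu''a$. The least order at $P$ of a coordinate of $a$ is $-E_P$, so $a''(P)\ne0$ for $P\in Z$.

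Both solutions have all their coordinates in $V_{2C+2}=V_{m-2}$. ∎

## 5. The code and its tests

We define a second $\mathbb F_q$-vector space $G_2$. An element consists of the following data.

- For each $j\le J$, a *block* of $2L$ *rows*, each row being an element of $V_m^{15}$.
- The translates $v^{\sigma_1}$ and $v^{\sigma_2}$ of every entry $v$ of every row. List the entries and their translates in a fixed order as $v_1,\dots,v_{R_0}$.
- Functions $v_{ji}\in V_{m+4}$, for $j\le J$ and $i\le R_0$, subject to
$$v_{ji}=v_i\ \text{ on }S_j.\tag{7}$$

All these conditions are linear. Put $G=G_1\oplus G_2$, and call its elements *words*. A word $\omega$ is a tuple of $R$ functions in $V_{m+4}$, so $\dim G=O(n)$. Its *symbol* at $P\in\mathcal P$ is
$$\omega(P)\in\Sigma:=\mathbb F_q^R,\qquad|\Sigma|=\Lambda.$$
Since $(m+4)n<N$, a word is determined by its symbols.

Consider the following equations on a word:
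$$c_{jk}=c_jc_k,\qquad v_{ji}=c_jv_i,\qquad\text{every row of block }j\text{ solves }\mathcal E_j(c_j).\tag{8}$$
Because the translates are coordinates of the word, these are polynomial equations in its $R$ coordinates. They have no constant terms, and their coefficients are regular on $\mathcal P$.

For any word, the difference of the two sides of each equation lies in $V_{m_*}$. Indeed, the pole orders along $H$ are at most $m+4$ for the products, $2m+2M+1$ for (E1), $(2B+1)m$ for (E2), and $3m+4$ for (E3).

We make three definitions.

- A symbol *passes at $P$* if it satisfies (8) with the coefficients evaluated at $P$, and its $J$ blocks are either all zero or all nonzero. A block is nonzero if some entry of one of its rows is nonzero. The zero symbol always passes.
- A word is *valid* if it satisfies (8) in $K$ and all its blocks are nonzero.
- A word is *tight* if it is valid and its symbol passes at every $P\in\mathcal P$.

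**Lemma 8.** Let $\omega\in G\setminus G_1$.

(a) If $\omega$ is valid, then for $P\in S_j$ we have $c_j(P)\in\{0,1\}$, and $\omega(P)=0$ if and only if $c_j(P)=0$. Exactly $Jt$ symbols of $\omega$ are zero.

(b) If $\omega$ is not valid, its symbols pass at no more than $N/4$ points.

*Proof.* (a) For $P\in S_j$, equations (2), (7) and (8) give
$$(c_j(P)-1)c_k(P)=0,\qquad(c_j(P)-1)v_i(P)=0$$
for all $k$ and $i$. Taking $k=j$ shows that $c_j(P)\in\{0,1\}$. If $c_j(P)=0$, then every $c_k$ and every $v_i$ vanishes at $P$. So do their products, and $\omega(P)=0$. The converse is immediate.

Block $j$ contains a nonzero solution of $\mathcal E_j(c_j)$. By Lemma 5, $c_j$ has exactly $t$ zeros in $S_j$.

(b) If an equation in (8) fails in $K$, it holds at no more than $m_*n=N/4$ points.

Otherwise (8) holds and some block is identically zero. Not all blocks are zero, since (8) would then force $\omega\in G_1$. A symbol of $\omega$ can therefore pass only where a fixed nonzero block vanishes. There are at most $mn\le N/4$ such points. ∎

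**Lemma 9.** For every $\gamma\in\mathcal S$ there is a subspace $U_\gamma\subset G_2$ with $|U_\gamma|\ge|G_1|^6$ such that $\gamma+u$ is tight for every nonzero $u\in U_\gamma$.

*Proof.* Let $c_1,\dots,c_J$ be the first coordinates of $\gamma$, and put
$$T=\bigcup_j\{P\in S_j:c_j(P)=0\}.$$
Let $V\subset V_2$ consist of the functions vanishing on $T\cup\sigma_1T\cup\sigma_2T$. By (R1) and (1),
$$\dim V\ge2n-n/12-3Jt\ge n.$$

For each $j$, take solutions $a_j',a_j''$ from Lemma 7. Given $(\nu_1,\dots,\nu_L)\in V^L$, let block $j$ have the rows
$$\nu_la_j',\quad\nu_la_j''\qquad(1\le l\le L),$$
and put $v_{ji}=c_jv_i$.

All entries and their translates lie in $V_m$ and vanish on $T$. Also $c_j=1$ on $S_j\setminus T$. Hence (7) holds, and we have an injective linear map $V^L\to G_2$. Its image $U_\gamma$ has dimension at least $Ln\ge6\dim G_1$.

If some $\nu_l$ is nonzero, all blocks are nonzero and (8) holds. So $\gamma+u$ is valid. At any $P\in\mathcal P$, Lemma 7 shows that block $j$ is nonzero exactly when some $\nu_l(P)$ is nonzero. This condition does not depend on $j$, so every symbol passes. ∎

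## 6. Removing the exceptional differences

Let $\mathcal G$ be the graph on $G$ in which $\xi$ and $\xi'$ are adjacent when $\xi-\xi'$ or $\xi'-\xi$ is tight. Lemma 8 says nothing about differences in $G_1$, so we keep one point from each coset of $G_1$.

**Proposition 10.** There is a set $X_0\subset G$, containing exactly one point of each coset of $G_1$, in which every independent set of $\mathcal G$ has size at most $8\alpha|X_0|$.

*Proof.* Put $\Delta=|G_1|^3$.

*Step 1. Every $A\subset G$ with $|A|\ge2\alpha|G|$ contains a vertex whose closed neighbourhood has at least $\Delta$ points in $A$.*

For at least $\alpha|G_2|$ elements $y\in G_2$, the fibre $\{x\in G_1:(x,y)\in A\}$ has density greater than $\alpha$. Each such fibre contains a pair $x,x'$ with $x-x'\in\mathcal S$.

By pigeonhole, one pair $(x,x')$ works for all $y$ in a set $Y\subset G_2$ of density at least $\alpha/|G_1|^2\ge|G_1|^{-3}$. Some coset of $U_{x-x'}$ contains at least $|G_1|^6/|G_1|^3=\Delta$ points of $Y$. Fix one of them, $y$. For every other one, $y'$, Lemma 9 shows that $(x,y)$ is adjacent to $(x',y')\in A$.

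*Step 2. A small family of containers.*

Fix an ordering of $G$. Given an independent set $I$, start with $A=G$ and $F=\varnothing$. While $|A|\ge2\alpha|G|$, take the first vertex $v\in A$ with the property in Step 1, and proceed as follows.

- If $v\in I$, add $v$ to $F$ and delete its closed neighbourhood from $A$.
- If $v\notin I$, delete only $v$ from $A$.

At the end, $I\subset F\cup A$ and
$$|F|\le\frac{|G|}{\Delta}\le\frac{\alpha|G_2|}{|G_1|}.$$
In particular, the *container* $F\cup A$ has size at most $3\alpha|G|$.

The whole run can be reconstructed from the final set $F$, since a chosen vertex belongs to $I$ exactly when it belongs to $F$. The number of containers is therefore at most
$$(|G|+1)^{\alpha|G_2|/|G_1|}\le e^{\alpha|G_2|}.$$
Here we used $\log(|G|+1)=O_p(n)$, whereas $|G_1|\ge1/\alpha$ grows exponentially by Proposition 3.

*Step 3. Random representatives.*

Choose one point uniformly and independently from each coset of $G_1$. This gives a set $X_0$ of size $|G_2|$.

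For a fixed container, the size $Z$ of its intersection with $X_0$ is a sum of independent Bernoulli variables, with $\mathbb EZ\le3\alpha|G_2|$. Thus
$$\mathbb Ee^Z\le e^{(e-1)\mathbb EZ}\le e^{6\alpha|G_2|},
\qquad\Pr\big(Z\ge8\alpha|G_2|\big)\le e^{-2\alpha|G_2|}.$$
By a union bound, with positive probability every container meets $X_0$ in fewer than $8\alpha|X_0|$ points. Every independent set lies in a container. ∎

Fix such an $X_0$. By Proposition 3,
$$|I|\le16e^{-\varepsilon_0n}|X_0|\quad\text{for every independent }I\subset X_0.\tag{9}$$
In particular, $X_0$ contains an edge.

## 7. Making the edges diameters

Fix $P\in\mathcal P$. Call two symbols $a,a'\in\Sigma$ *compatible* if $a-a'$ or $a'-a$ passes at $P$. Equal symbols are compatible.

Let $\Omega_P$ be the disjoint union of the set of ordered compatible pairs and the set of unordered incompatible pairs. Then $|\Omega_P|\le\Lambda^2$. Define
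$$F_P(a)=\{(a,a'):a'\text{ is compatible with }a\}\ \cup\ \{\{a,a'\}:a'\text{ is incompatible with }a\}.$$
This subset of $\Omega_P$ has exactly $\Lambda$ elements. For $a\ne a'$, the intersection $F_P(a)\cap F_P(a')$ is empty if the symbols are compatible, and has one element otherwise.

For a word $\xi$, put
$$F(\xi)=\bigsqcup_{P\in\mathcal P}F_P(\xi(P)).$$
This is a set of size $\Lambda N$ in a ground set of size at most $\Lambda^2N$. The map $F$ is injective. For $\omega=\xi-\xi'$, we have
$$|F(\xi)\cap F(\xi')|=\Lambda\,\#\{P:\omega(P)=0\}+\#\{P:\text{neither }\omega(P)\text{ nor }-\omega(P)\text{ passes at }P\}.$$

Now let $\xi,\xi'\in X_0$ be distinct. Then $\omega\notin G_1$, and Lemma 8 gives two cases.

- **Case I: $\omega$ or $-\omega$ is valid.** Then $|F(\xi)\cap F(\xi')|\ge\Lambda Jt$. All edges fall under this case, and they attain equality.
- **Case II: neither is valid.** Each sign passes at no more than $N/4$ points. By (1),
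$$|F(\xi)\cap F(\xi')|\ge N/2\ge3p\Lambda Jt.$$

### Proof of Theorem 1

Fix any admissible prime $p$. Let $X$ be the set of characteristic vectors of the sets $F(\xi)$, $\xi\in X_0$. They all have the same weight. By the two cases, the smallest intersection size is $\Lambda Jt$, and every edge attains it. So every edge is a diameter of $X$.

A subset of smaller diameter is therefore independent. By (9), it has at most $16e^{-\varepsilon_0n}|X|$ points.

Given a large $d$, choose the largest prime $\ell$ for which
$$(\Lambda^2+2)Jn+1\le d.\tag{10}$$
Since $J$ and $\Lambda$ do not depend on $\ell$, Bertrand's postulate shows that $n/d$ is bounded below by a positive constant. Padding with zeros places $X$ in $\{0,1\}^d$ and proves the lower bound. Schramm's upper bound [21] then gives $b(d)=e^{\Theta(d)}$. ∎

### Proof of Theorem 2

Put $\rho=\cos(\pi/p)$ and $\zeta=e^{\pi i(p-1)/p}$, where $\pi$ now has its usual meaning. Then $\zeta$ is a $p$th root of unity with real part $-\rho$. No $p$th root of unity has smaller real part.

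Choose an $\mathbb F_p$-linear map $\tau:\mathbb F_q\to\mathbb F_p$ with $\tau(1)=1$. For a word $\xi$ and $P\in S_j$, let $c_\xi(P)$ be the value at $P$ of its coordinate $c_j$. Identifying $\mathbb C$ with $\mathbb R^2$, define
$$\psi(\xi)=\Big(\mathbf 1_{F(\xi)},\ \sqrt{p\Lambda}\,\big(\zeta^{\tau(c_\xi(P))}\big)_{P\in\mathcal P}\Big).$$
These vectors lie in a space of dimension at most $(\Lambda^2+2)N$, and each has squared norm $(p+1)\Lambda N$.

In Case I, Lemma 8(a) shows that $c_\xi(P)-c_{\xi'}(P)$ is zero at exactly $Jt$ points and is $\pm1$ elsewhere. Therefore
$$\langle\psi(\xi),\psi(\xi')\rangle\ge\beta:=\Lambda Jt+p\Lambda\big((1+\rho)Jt-\rho N\big),$$
with equality on edges. In Case II, (1) gives
$$\langle\psi(\xi),\psi(\xi')\rangle\ge N/2-p\Lambda\rho N\ge\beta.$$
So every edge is a diameter of $\psi(X_0)$. The squared diameter is
$$2\big((p+1)\Lambda N-\beta\big)\ge2p\Lambda N(1+\rho).$$

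After scaling the diameter to one, the set lies on a sphere of radius $r'$, where
$$(r')^2\le\frac{p+1}{2p\,(1+\cos(\pi/p))}.$$
The right side tends to $1/4$ as $p\to\infty$. Given $r>1/2$, fix an admissible prime $p$ for which it is at most $r^2$. Append the constant coordinate $\sqrt{r^2-(r')^2}$. This preserves distances and puts the set on a sphere of radius exactly $r$.

Choose $\ell$ by (10) and pad with zeros. By (9), every partition into parts of smaller diameter has at least $e^{\varepsilon_0n}/16$ parts. For large $d$, this is at least $e^{\varepsilon_rd}$ with a suitable $\varepsilon_r>0$. ∎
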